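\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\XX}{\mathfrak X}
\newcommand{\bb}{\mathfrak b}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
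\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\diag}{\operatorname{diag}}

\title[A local converse theorem in families]{A local converse theorem in families for archimedean $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that gamma factors twisted by characters, viewed as operators on Whittaker spaces, determine the category of Casselman--Wallach representations of $\GL_n(\R)$ or $\GL_n(\C)$ modulo the non-generic ones. We then recover every block of the whole category from the space on which these gamma factors are coordinates.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field. Local converse theorems ask how much of the representation theory of $\GL_n(F)$ is seen by twisted gamma factors. For non-archimedean $F$, an irreducible generic representation is determined by its twists of rank at most $n-1$ (Henniart \cite{Henniart}), and in fact by those of rank at most $[\frac n2]$ (Chai \cite{Chai}, Jacquet and Liu \cite{JL}). Moss (\cite{Moss}) and Liu and Moss (\cite{LM}) extended these results to families of representations, and Helm and Moss (\cite{HM}) used such a theorem to establish the local Langlands correspondence in families. For archimedean $F$, Adrian and Takeda (\cite{AT}) showed that twists by characters already determine an irreducible generic representation. They argue with Langlands parameters, and they ask for a proof through the Rankin--Selberg theory of Jacquet (\cite{Jacquet}).

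In this paper, we give such a proof, for a theorem about all representations of finite length and the maps between them. Let $F=\R$ or $\C$, let $n\geq 2$, and let $\CC$ be the category of Casselman--Wallach representations of $G=\GL_n(F)$. For $V\in\CC$, let $\Wh(V)$ be the finite dimensional space dual to the continuous Whittaker functionals on $V$. We call $V$ {\it degenerate} if $\Wh(V)=0$. For each character $\eta$ of $F^\times$, the $\GL_n\times\GL_1$ functional equation defines a meromorphic function $\gamma(s,V\times\eta,\psi)$ with values in $\End(\Wh(V))$; see Proposition \ref{P:FE}.

\begin{ThmA}
Let $V,V'\in\CC$.
\begin{enumerate}[(1)]
\item A subspace of $\Wh(V)$ equals $\Wh(V_1)$ for some subrepresentation $V_1$ of $V$ if and only if it is stable under $\gamma(s,V\times\eta,\psi)$ for all unitary characters $\eta$.
\item Assume that $V$ has no nonzero degenerate quotient and that $V'$ has no nonzero degenerate subrepresentation. Then every linear map $\phi:\Wh(V)\to\Wh(V')$ with
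\[
\phi\circ\gamma(s,V\times\eta,\psi)=\gamma(s,V'\times\eta,\psi)\circ\phi
\]
for all unitary $\eta$ comes from a unique intertwining operator $V\to V'$.
\end{enumerate}
\end{ThmA}

The theorem of \cite{AT} is the case of (2) in which $V$ and $V'$ are irreducible.

Next we determine which operators occur. Put $Y=\C/2\Z$ if $F=\R$ and $Y=\C$ if $F=\C$, and form the complex analytic space
\[
\XX=\Sym^n(\C)\times_{\Sym^n(\C/\Z)}\Sym^n(Y).
\]
Every character $\chi$ of the diagonal torus gives a point of $\XX$ (see \S\ref{S:space}). The following is an archimedean local Langlands correspondence in infinitesimal families.

\begin{ThmB}
The twisted gamma factors separate the points of $\XX$ and topologically generate its completed local rings. The functor $\Wh$ is an equivalence from the category of $V\in\CC$ with no nonzero degenerate subrepresentation or quotient onto the category of coherent sheaves of finite length on $\XX$.
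\end{ThmB}

The degenerate representations can be recovered from $\XX$ as well. Let $\XX'$ be the space of triples $(x,D,\mu)\in\C\times\Sym^{n-1}(\C)\times\Sym^n(Y)$ with $([x]+D,\mu)\in\XX$, and define $p,q:\XX'\to\XX$ by
\[
q(x,D,\mu)=([x]+D,\mu),\qquad p(x,D,\mu)=([x+1]+D,\mu).
\]
Let $\Delta:\Sym^n(\C)\to\XX$ be the section given by the natural map $\C\to Y$. Let $\tau$ be the automorphism of $\XX$ which subtracts $1$ from each entry of the first component. Put
\[
\BB_{j,k}=\tau_*^k\,(p_*q^*)^j\,\Delta_*\mathcal O .
\]

\begin{ThmC}
For $\bb\in\XX$, let $\CC_\bb$ consist of those $V\in\CC$ all of whose composition factors occur in principal series induced from characters over $\bb$. Then $\CC=\bigoplus_\bb\CC_\bb$. Let $R_\bb$ be the completed local ring of $\XX$ at $\bb$, and let $B_\bb$ be the completed stalk of $\bigoplus_{0\leq j,k\leq r}\BB_{j,k}$. If $r$ is large enough, then $\CC_\bb$ is equivalent to the category of finite dimensional right modules over $\End_{R_\bb}(B_\bb)$.
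\end{ThmC}

The proof of Theorem A rests on the fact that the mirabolic subgroup and its transpose generate $G$. This use of the functional equation goes back to Jacquet, Piatetski-Shapiro and Shalika (\cite{JPSS}) and to \cite{Henniart}. Characters suffice because all Whittaker functions on archimedean $\GL_{n-1}$ come from principal series.

Let us say what was known of Theorems B and C. For $F=\C$, descriptions of this kind are due to Soergel (\cite{Soergel1, Soergel2}), with an algebraically defined functor in place of $\Wh$. The new point there is the role of gamma factors. For real groups, Bezrukavnikov and Vilonen (\cite{BV}) treat the principal block of a quasi-split group. Theorem C is modelled on these works, and covers all blocks of $\GL_n(\R)$, including singular and non-integral ones. We do not prove the Koszul duality that \cite{BV} obtains for the principal block. Our results are also purely local, and they do not reduce the number of twists in any global converse theorem.

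\quad

\begin{center}{\bf Notations}\end{center}

We write $|\cdot|$ for the normalized absolute value of $F$, so $|z|=z\bar z$ if $F=\C$, and we take $\psi(x)=e^{2\pi i\operatorname{Tr}_{F/\R}(x)}$. Characters need not be unitary. We let $T$ be the diagonal torus of $G$ and $N=N_n$ the upper unipotent subgroup, on which $\psi(u)=\psi(\sum u_{i,i+1})$. The mirabolic subgroup $P=P_n$ consists of the matrices with last row $(0,\dots,0,1)$. We let $K$ be $\mathrm O(n)$ or $\mathrm U(n)$, and $\g$, $\mathfrak k$ the complexified Lie algebras of $G$, $K$. The antidiagonal permutation matrix is $w_n$.

The objects of $\CC$ are the smooth admissible Fr\'echet representations of moderate growth and finite length. Subrepresentations are closed. By the Casselman--Wallach theorem (\cite[Chapter 11]{Wallach}), we identify $\CC$ with the abelian category of $(\g,K)$-modules of finite length. We put $t=(t_1,\dots,t_n)$ and $A_k=\C[[t]]/(t_1,\dots,t_n)^k$. A subspace is {\it stable} under a meromorphic family of operators if it is stable under the values at all regular points.

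\section{Preliminaries}

\subsection{Characters and their gamma factors}
We attach to a character $\chi$ of $F^\times$ a pair $(a,y)\in\C\times Y$ as follows:
\[
\sign^\ep|\cdot|^a\longmapsto(a,\,a-\ep)\quad(F=\R),\qquad z^a\bar z^{b}\longmapsto(a,b)\quad(F=\C).
\]
This is a bijection onto the pairs with $a\equiv y$ modulo $\Z$. Twisting by $|\cdot|^s$ adds $(s,s)$, and twisting by the inclusion $\nu:F^\times\to\C^\times$ adds $(1,0)$. With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\ep\in\{0,1\}$, Tate's gamma factors are
\begin{align}
\label{E:Tate}\gamma(s,\sign^\ep|\cdot|^a,\psi)&=i^\ep\,\frac{\Gamma_\R(1-s-a+\ep)}{\Gamma_\R(s+a+\ep)},\\
\notag\gamma(s,z^a\bar z^b,\psi)&=i^{a-b}(2\pi)^{2s+a+b-1}\,\frac{\Gamma(1-s-b)}{\Gamma(s+a)}.
\end{align}
From $\Gamma(s+1)=s\Gamma(s)$ we get, for both fields,
\begin{equation}\label{E:shift}
\gamma(s,\nu\chi,\psi)=\frac{2\pi i}{s+a}\,\gamma(s,\chi,\psi).
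\end{equation}
If $F=\C$, the same holds with $\bar\nu$ and $b$ in place of $\nu$ and $a$.

\subsection{Whittaker spaces}
For $V\in\CC$, let $\ell:V\to\Wh(V)$ be the quotient by the closed span of the vectors $uv-\psi(u)v$ with $u\in N$, and put $W_v(g)=\ell(gv)$. The functor $\Wh$ is exact (\cite[Theorem 8.2]{CHM}).

Let $\chi=(\chi_1,\dots,\chi_n)$ be a character of $T$, and let $I(\chi)$ be the normalized principal series. Put $\chi_t=(\chi_1|\cdot|^{t_1},\dots,\chi_n|\cdot|^{t_n})$, and realize all the $I(\chi_t)$ on one space of functions on $K$. The Jacquet integral $J_t$ is entire in $t$, and for every $t$ it is a basis of the continuous Whittaker functionals on $I(\chi_t)$ (\cite[Theorem 15.4.1]{Wallach}).

We may also view $\chi_t$ as a character with values in $A_k^\times$. Inducing it gives $I_k(\chi)\in\CC$, with a commuting action of $A_k$. The Taylor polynomial of $J_t$ is a surjective $A_k$-linear map $\Wh(I_k(\chi))\to A_k$. By exactness the two sides have the same dimension, so
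\[
\Wh(I_k(\chi))=A_k.
\]

\subsection{Projective modules}\label{S:proj}
Let $Z$ be the center of $U(\mathfrak{gl}_n(\C))$, where $\mathfrak{gl}_n(\C)$ is $\g$ if $F=\R$ and the holomorphic factor of $\g$ if $F=\C$. We identify $Z$ with the symmetric polynomials in $n$ variables. If $\chi_i$ corresponds to $(a_i,y_i)$, then $Z$ acts on $I(\chi)$ by evaluation at $(a_1,\dots,a_n)$.

For a finite dimensional representation $\sigma$ of $K$, put $Q_\sigma=U(\g)\otimes_{U(\mathfrak k)}\sigma$. This module represents the exact functor $\Hom_K(\sigma,-)$. Its associated graded module is $\C[\mathfrak s]\otimes\sigma$, where $\mathfrak s$ is the space of complex symmetric matrices if $F=\R$ and of all complex matrices if $F=\C$. The symbols of the generators of $Z$ are the coefficients of the characteristic polynomial. By \cite{Kostant1, KR}, $\C[\mathfrak s]$ is free over the algebra they generate, with $K$-isotypic components of finite rank. Hence the same is true of $Q_\sigma$ over $Z$.

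Fix $\la\in\Sym^n(\C)$, with maximal ideal $\m=\m_\la$ of $Z$ and completion $\wh Z$. Let $\MM$ be the category of $(\g,K)$-modules with a compatible action of $\wh Z$ which are finitely generated over the noetherian ring $\wh Z\otimes_ZU(\g)$. The modules $\wh Q_\sigma=\wh Z\otimes_ZQ_\sigma$ are projective in $\MM$, and every $M\in\MM$ is a quotient of one of them. So the $K$-isotypic components of $M$ are finite over $\wh Z$, and $M/\m^kM\in\CC$.

If $\{a_i\}=\la$, let $\wh I(\chi)$ be the module of $K$-finite vectors in $\varprojlim I_k(\chi)$. Since $\C[[t]]$ is finite over $\wh Z$, Nakayama's lemma on each $K$-type shows that $\wh I(\chi)\in\MM$.

The second part of the next lemma is known (see \cite{DS}), but we need the first part as well.

\begin{Lem}\label{L:sub}
Each $\wh Q_\sigma$ embeds in a finite sum of modules $\wh I(\chi)$. Each $V\in\CC$ is a subquotient of a finite sum of representations $I_k(\chi)$.
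\end{Lem}
\begin{proof}
For a character $\delta$ of $T\cap K$, the principal series with $\chi|_{T\cap K}=\delta$ form a polynomial family $I_\delta\otimes\C[a_1,\dots,a_n]$, where $I_\delta$ is a fixed $K$-module. The space $\Hom_K(\sigma,I_\delta)$ vanishes for all but finitely many $\delta$. Choosing bases of these spaces, we get a map from $Q_\sigma$ to a finite sum of such families.

An element of its kernel is killed by every map to a principal series, and hence by every map to a finite dimensional algebraic representation of $G$. But the elements of $Q_\sigma$ are distributions at the base point of a homogeneous vector bundle on $G/K$, and algebraic sections have arbitrary jets there. So the map is injective. Tensoring with the flat $Z$-algebra $\wh Z$ gives an embedding $\wh Q_\sigma\subset\wh I$, where $\wh I$ is a finite sum of modules $\wh I(\chi)$.

For the second assertion, we may assume that $\m^kV=0$. Then $V$ is a quotient of some $\wh Q_\sigma/\m^k\wh Q_\sigma$. By the Artin--Rees lemma, $\wh Q_\sigma\cap\m^{k'}\wh I\subset\m^k\wh Q_\sigma$ for large $k'$. So $V$ is a subquotient of $\wh I/\m^{k'}\wh I$, which is a quotient of a sum of $I_{k''}(\chi)$'s.
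\end{proof}

\section{Local converse theorem}

\subsection{Restriction to the mirabolic subgroup}
We need Whittaker functions whose restriction to $P$ takes values in a given line. For irreducible representations, statements of this type are in \cite{Jacquet2, Kemarsky}.

\begin{Lem}\label{L:Kirillov}
Let $\alpha_0\in C_c^\infty(F^\times)$ satisfy $\alpha_0(1)=1$. There is a function $\alpha$ on $P$ with $\alpha(\diag(y,1,\dots,1))=\alpha_0(y)$ which has the following property. For every $V\in\CC$ and $w\in\Wh(V)$, there exists $v\in V$ such that $W_v(p)=\alpha(p)w$ for all $p\in P$.
\end{Lem}
\begin{proof}
Let $\mathcal W_n$ be the space of continuous functions $W$ of moderate growth on $P_n$ with $W(up)=\psi(u)W(p)$ for $u\in N_n$. For a Schwartz function $\varphi$ on $P_n$, put $(\varphi W)(p)=\int W(pp')\varphi(p')\,dp'$, using a left Haar measure. By induction on $n$ we construct $\alpha=\alpha_n$ with this property: every neighborhood of $1$ in $P_n$ contains the compact support of a probability measure $\mu$ such that, for some $\varphi$,
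\begin{equation}\label{E:rankone}
\varphi W=\Big(\int W\,d\mu\Big)\alpha_n\qquad\text{for all }W\in\mathcal W_n.
\end{equation}
The group $P_1$ is trivial, and we take $\alpha_1=1$.

Let $m=n-1\geq1$, so that $P_n=F^m\rtimes\GL_m(F)$, and let $e=(0,\dots,0,1)\in F^m$. Integrating first over $F^m$, we get
\[
(\varphi W)(g)=\int_{\GL_m(F)}W(gh)\,\Phi(eg,h)\,dh\qquad(g\in\GL_m(F)).
\]
Here $\Phi$ is a partial Fourier transform of $\varphi$ times $|\det h|^{-1}$, so it can be any Schwartz function on $F^m\times\GL_m(F)$.

For a row vector $\xi$ with $\xi_m\neq0$, let $r(\xi)$ be the identity matrix with its last row replaced by $\xi$. Take $\beta,\beta'\in C_c^\infty(\{\xi_m\neq0\})$ with $\beta(e)=1$, and take $\beta=\alpha_0$ if $m=1$. Let $(\varphi_1,\mu_1)$ satisfy \eqref{E:rankone} for $P_m$, and put
\[
\Phi(\xi,h)=\beta(\xi)\,\beta'(\xi h)\,\varphi_1\big(r(\xi)\,h\,r(\xi h)^{-1}\big).
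\]
This is a Schwartz function. In the coordinates $h=r(\xi)^{-1}p'r(\xi')$ with $p'\in P_m$, the Haar measure is $c(\xi')\,dp'\,d\xi'$ for a positive smooth function $c$. So for $p\in P_m$,
\[
(\varphi W)(p\,r(\xi))=\beta(\xi)\alpha_m(p)\iint W(p'r(\xi'))\,d\mu_1(p')\,\beta'(\xi')c(\xi')\,d\xi',
\]
and $\varphi W$ vanishes on the rest of $\GL_m(F)$. We define $\alpha_n\in\mathcal W_n$ by $\alpha_n(p\,r(\xi))=\beta(\xi)\alpha_m(p)$, extended by zero on $\GL_m(F)$. Choosing $\beta'\geq0$ supported near $e$ with $\int\beta'c=1$ completes the induction.

Now let $v\in V$ and $v'=\int\varphi(p)\,pv\,dp$. By \eqref{E:rankone}, the restriction of $W_{v'}$ to $P$ is $\alpha\cdot\int W_v\,d\mu$, and $\int W_v\,d\mu$ is as close to $\ell(v)$ as we like. So the $w$ for which the assertion holds form a dense subspace of the finite dimensional space $\Wh(V)$.
\end{proof}

\subsection{Rankin--Selberg integrals}
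For a Whittaker function $W$ on $G$, possibly vector valued, put $\wt W(g)=W(w_n{}^tg^{-1})$. For a character $\eta$ of $F^\times$, put
\begin{align*}
\Psi(s,W,\eta)&=\int_{F^\times}W(\diag(y,1,\dots,1))\,\eta(y)|y|^{s-\frac{n-1}2}\,d^\times y,\\
\wt\Psi(s,W,\eta)&=\int_{F^\times}\int_{F^{n-2}}\wt W\left(\begin{pmatrix}y&&\\x&1_{n-2}&\\&&1\end{pmatrix}\begin{pmatrix}1&\\&w_{n-1}\end{pmatrix}\right)\eta^{-1}(y)|y|^{s-\frac{n-1}2}\,dx\,d^\times y.
\end{align*}
Let $W'$ be a $\psi^{-1}$-Whittaker function of a principal series $I(\eta_1,\dots,\eta_{n-1})$ of $\GL_{n-1}(F)$, and put
\[
\Psi(s,W,W')=\int_{N_{n-1}\backslash\GL_{n-1}(F)}W(\diag(h,1))\,W'(h)\,|\det h|^{s-\frac12}\,dh.
\]

We use the following results of \cite[\S2]{Jacquet}, for $W(g)=J_t(gf)$ with $f$ a fixed function on $K$. The integrals converge for large $\operatorname{Re}(s)$, locally uniformly in $t$. Each is an entire function of $(s,t)$ times the corresponding product of Tate $L$-factors. With $\gamma(s,\eta)=\prod_i\gamma(s+t_i,\chi_i\eta,\psi)$, they satisfy
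\begin{align}
\label{E:FE1}\wt\Psi(1-s,W,\eta)&=\eta(-1)^{n-1}\gamma(s,\eta)\,\Psi(s,W,\eta),\\
\label{E:FE2}\Psi(1-s,\wt W,\wt{W'})&=\prod_{j=1}^{n-1}\big(\eta_j(-1)^{n-1}\gamma(s,\eta_j)\big)\,\Psi(s,W,W').
\end{align}
(The joint holomorphy also follows from the statements for fixed $t$. The quotient by the $L$-factor has at most exponential growth in vertical strips. So Cauchy's formula, with a Gaussian factor, recovers it from two vertical lines on which one side or the other converges.)

\begin{Lem}\label{L:density}
Let $W$ be a scalar Whittaker function of some $V\in\CC$. If $\Psi(s,W,W')=0$ for all $W'$ as above and all large $\operatorname{Re}(s)$, then $W$ vanishes on $P$.
\end{Lem}
\begin{proof}
The function $W$ and its derivatives have uniform moderate growth, and they decrease rapidly as any simple root of $G$ becomes large. On the torus of $\GL_{n-1}$, the determinant is a product of positive powers of all these roots. So for large $s$, the function $W(\diag(h,1))|\det h|^{s-1/2}$ lies in the Harish-Chandra Schwartz space of $(N_{n-1},\psi)\backslash\GL_{n-1}(F)$.

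Every irreducible generic representation is a quotient of a principal series, so its Whittaker functions are among the $W'$. By the Whittaker--Plancherel formula (\cite[Chapter 15]{Wallach}, \cite[\S2.14]{BP}), a Schwartz function orthogonal to the Whittaker functions of all tempered representations is zero. Finally, $P=N\cdot\GL_{n-1}(F)$.
\end{proof}

\subsection{Gamma factors as operators}

\begin{Prop}\label{P:FE}
Let $V\in\CC$. The above integrals for $W=W_v$ converge in a half plane and continue meromorphically. There is a unique $\End(\Wh(V))$-valued meromorphic function $\gamma(s,\eta)=\gamma(s,V\times\eta,\psi)$ such that \eqref{E:FE1} holds for all $W_v$. These operators commute with each other, are invertible for general $s$, and satisfy \eqref{E:FE2}. They commute with the maps induced by morphisms in $\CC$.
\end{Prop}
\begin{proof}
For $V=I_k(\chi)$, we take Taylor polynomials in $t$. This gives the analytic assertions and both equations, with
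\begin{equation}\label{E:gammaI}
\gamma(s,I_k(\chi)\times\eta,\psi)=\prod_{i=1}^n\gamma(s+t_i,\chi_i\eta,\psi)\in A_k.
\end{equation}
The same then holds for a finite sum $I$ of such representations.

Given $\eta$, choose $\alpha_0$ in Lemma \ref{L:Kirillov} so that $c(s)=\int\alpha_0(y)\eta(y)|y|^{s-\frac{n-1}2}d^\times y$ is not identically zero. Then for any $V$ and any $w\in\Wh(V)$ there is $v\in V$ with
\begin{equation}\label{E:test}
\Psi(s,W_v,\eta)=c(s)w.
\end{equation}
Suppose $V\subset I$. Then $\Wh(V)\subset\Wh(I)$, and the left-hand side of \eqref{E:FE1} lies in $\Wh(V)$ for $v\in V$. By \eqref{E:test}, $\Wh(V)$ is stable under $\gamma(s,I\times\eta,\psi)$. So the operators and both equations pass to all subquotients of $I$, and hence to all of $\CC$ by Lemma \ref{L:sub}. Uniqueness and compatibility with morphisms follow from \eqref{E:FE1} and \eqref{E:test}.
\end{proof}

\subsection{Proof of Theorem A}
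Twisting $\eta$ by $|\cdot|^u$ only shifts $s$, so we may allow all characters $\eta$.

(1) The condition is necessary by Proposition \ref{P:FE}. Conversely, let $U\subset\Wh(V)$ be stable, and put
\[
V_1=\{v\in V: W_v(P)\subset U\}.
\]
This is a closed subspace stable under $P$. We claim that the following conditions on $v\in V$ are equivalent:
\begin{enumerate}[(a)]
\item $W_v(P)\subset U$;
\item $\Psi(s,W_v,W')$ takes values in $U$ for all $W'$;
\item $\Psi(1-s,\wt W_v,\wt{W'})$ takes values in $U$ for all $W'$;
\item $\wt W_v(P)\subset U$.
\end{enumerate}
Indeed, (a) and (b) are equivalent by Lemma \ref{L:density}, applied to the linear forms that vanish on $U$. The same lemma, for $\psi^{-1}$ and the twist of $V$ by $g\mapsto{}^tg^{-1}$, shows that (c) and (d) are equivalent. Finally, (b) and (c) are equivalent by \eqref{E:FE2}, because each $\gamma(s,V\times\eta_j,\psi)$ maps $U$ onto $U$ for general $s$.

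Condition (d) says that $W_v(w_n{}^tP)\subset U$, so $V_1$ is also stable under ${}^tP$. As $P$ and ${}^tP$ generate $G$, the space $V_1$ is a subrepresentation. We have $\Wh(V_1)=\ell(V_1)\subset U$ by definition, and Lemma \ref{L:Kirillov} gives equality.

(2) The graph $U$ of $\phi$ is a stable subspace of $\Wh(V\oplus V')$. So $U=\Wh(V_1)$ for some $V_1\subset V\oplus V'$. The projection $V_1\to V$ becomes an isomorphism under $\Wh$, so its kernel and cokernel are degenerate. The kernel lies in $V'$ and the cokernel is a quotient of $V$, so both vanish. Hence $V_1$ is the graph of a morphism inducing $\phi$. The difference of two such morphisms has degenerate image in $V'$, and is therefore zero. \qed

\section{The space of gamma factors}\label{S:space}

\subsection{Local rings}
A character $\chi$ of $T$, with coordinates $(a_i,y_i)$, gives the point $\bb=(\{a_i\},\{y_i\})$ of $\XX$. We then write $\chi\in\bb$. Every point of $\XX$ arises from a nonempty finite set of characters.

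Fix $\chi\in\bb$. Let $S^0$, $S^1$ and $S^2$ be the stabilizers in the symmetric group of the tuples $(a_i\bmod\Z)$, $(a_i)$ and $(y_i)$. The completed local ring of $\XX$ at $\bb$ is
\[
R_\bb=\C[[t]]^{S^1}\otimes_{\C[[t]]^{S^0}}\C[[t]]^{S^2}.
\]
The first factor is the ring $\wh Z$ of \S\ref{S:proj}. The ring $R_\bb$ is topologically generated by the coefficients of the polynomials
\[
g_a(s)=\prod_{a_i=a}(s+t_i)\otimes1\qquad\text{and}\qquad f_y(s)=1\otimes\prod_{y_i=y}(s+t_i).
\]
For each $\chi'\in\bb$, the family $\chi'_t$ gives a homomorphism $\iota_{\chi'}:R_\bb\to\C[[t]]$.

\begin{Lem}\label{L:inj}
The map $\iota=(\iota_{\chi'}):R_\bb\to\prod_{\chi'\in\bb}\C[[t]]$ is injective and finite.
\end{Lem}
\begin{proof}
Finiteness is clear. The ring $R_\bb$ is free over $\C[[t]]^{S^0}$, so it embeds in $L^{S^1}\otimes_{L^{S^0}}L^{S^2}$, where $L$ is the fraction field of $\C[[t]]$. By Galois theory, the maps $h\otimes h'\mapsto h\cdot w(h')$ for $w\in S^0$ are jointly injective on this algebra. The map for $w$ restricts to $\iota_{\chi'}$, where $\chi'$ has coordinates $(a_i,y_{w^{-1}(i)})$.
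\end{proof}

\subsection{Generation by gamma factors}

\begin{Prop}\label{P:generate}
Let $k\geq1$, and let $\Gamma$ be the subalgebra of $\prod_{\chi\in\bb}A_k$ generated by the values of the functions \eqref{E:gammaI}. Then $\Gamma$ is the image of $R_\bb$. Moreover, the scalar functions $\prod_i\gamma(s,\chi_i\eta,\psi)$ determine $\bb$.
\end{Prop}
\begin{proof}
Choose a representative $a^0\in\C$ of each class $a\bmod\Z$. For $y\in Y$, let $\chi^y$ be the character with coordinates $(a^0,y)$, where $a^0\equiv y$. By \eqref{E:shift},
\[
\gamma(s,\chi_i\eta,\psi)=\rho_{a_i}(s)\,\gamma(s,\chi^{y_i}\eta,\psi),
\]
where the rational function $\rho_a$ depends only on $a$ and $\eta$. So \eqref{E:gammaI} equals
\[
\prod_a\prod_{a_i=a}\rho_a(s+t_i)\cdot\prod_y\prod_{y_i=y}\gamma(s+t_i,\chi^y\eta,\psi).
\]
For $s$ outside a discrete set, this is $\iota_\chi$ of an element of $R_\bb$ that does not depend on $\chi\in\bb$. Hence $\Gamma$ lies in the image of $R_\bb$. In particular $\Gamma$ is a local Artinian ring.

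For the converse we use the following remark. Suppose that a $\Gamma$-valued meromorphic function is, in each factor $A_k$, a unit of $A_k[[s]]$ times $\iota_\chi(g_a)$. Its Taylor coefficients at $0$ lie in $\Gamma$. By Weierstrass preparation over $\Gamma$, and its uniqueness over $A_k$, the coefficients of $g_a$ map into $\Gamma$. The same applies to $f_y$.

By \eqref{E:shift}, the ratio of the functions \eqref{E:gammaI} for $\eta=1$ and $\eta=\nu$ is
\begin{equation}\label{E:bs}
(2\pi i)^{-n}\prod_i(s+a_i+t_i).
\end{equation}
Replacing $s$ by $s-a$ and using the remark, we obtain the coefficients of $g_a$. It remains to treat $f_y$.

{\it Complex case.} We repeat the last step with $\bar\nu$ in place of $\nu$.

{\it Real case.} Let $\eta$ have coordinates $(a',-y)$, with $\operatorname{Re}(a')$ very negative. By \eqref{E:Tate}, each $\gamma(s,\chi_i\eta,\psi)$ is holomorphic at $s=0$. It has a simple zero there if $y_i=y$, and it is nonzero there otherwise. So \eqref{E:gammaI} is a unit times $\iota_\chi(f_y)$, and the remark applies.

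For $k=1$, the same computations express the multiplicities of each $a$ and each $y$ in $\bb$ as orders of vanishing. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorem B}
The first assertion follows from Lemma \ref{L:inj} and Proposition \ref{P:generate}. Here we note that, by the Artin--Rees lemma, $R_\bb$ has the topology induced by $\iota$.

Let $I$ be a finite sum of representations $I_k(\chi)$. Then $\prod_\bb R_\bb$ acts on $\Wh(I)$ through the maps $\iota_\chi$. The algebra generated by the gamma operators has different characters on the summands with different $\bb$, so it contains the projections onto them. Hence it equals the image of $\prod_\bb R_\bb$.

If $V$ is a subquotient of $I$, then $\Wh(V)$ thus becomes a sheaf of finite length on $\XX$. Each element of $\prod_\bb R_\bb$ acts as a polynomial in the gamma operators of $V$, and one polynomial serves for any finite set of $V$'s and choices of $I$. So the sheaf structure does not depend on $I$. Its subsheaves are the stable subspaces, and sheaf maps are the linear maps that commute with the gamma operators. Full faithfulness is now Theorem A (2).

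By Lemma \ref{L:inj} and the Artin--Rees lemma, every $R_\bb$-module of finite length is a subquotient of some $\Wh(I)$. By Theorem A (1) and exactness, it equals $\Wh(V)$ for a subquotient $V$ of $I$. We replace $V$ by its smallest subrepresentation with degenerate quotient, and then divide by the largest degenerate subrepresentation. This leaves $\Wh(V)$ unchanged and puts $V$ in the required subcategory. \qed

In particular, for each $\bb$ there is exactly one irreducible generic representation $\pi_\bb$ such that $\Wh(\pi_\bb)$ is supported at $\bb$. More generally, let $A$ be a finite dimensional local commutative $\C$-algebra. Then $\XX(A)$ classifies the $V$ as in Theorem B with an action of $A$ for which $\Wh(V)$ is free of rank one.

\section{The whole category}

\subsection{Converse theorem for projective modules}
We return to the category $\MM$ attached to $\la$. For $M\in\MM$, put
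\[
\Wh(M)=\varprojlim_k\Wh(M/\m^kM).
\]
This functor is exact by the Artin--Rees lemma. The module $\Wh(M)$ is finite over $\wh Z$, and it is a finite direct sum of $R_\bb$-modules $\Wh(M)_\bb$, with $\bb$ lying over $\la$. We write $\Hom_R$ for the maps that respect this structure. Let $\KK$ be the fraction field of $\wh Z$.

\begin{Lem}\label{L:torsion}
The module $\wh I(\chi)\otimes_{\wh Z}\KK$ is semisimple and isotypic. If $L\in\MM$ and $\Wh(L)=0$, then $zL=0$ for some nonzero $z\in\wh Z$.
\end{Lem}
\begin{proof}
Let $\KK'=\C[[t]]\otimes_{\wh Z}\KK$, which is the fraction field of $\C[[t]]$. The representation $I(\chi_t)$ is irreducible for some $t\in\C^n$ (\cite{SV}), and $\g$ acts by matrices that are polynomial in $t$. By Burnside's theorem, applied to each finite set of $K$-types, $\wh I(\chi)\otimes\KK$ is irreducible over $\KK'$. So every nonzero $\KK$-submodule spans it over $\KK'$, and in particular meets every $K$-type. Hence it has an irreducible $\KK$-submodule, and it is a finite sum of $\KK'$-multiples of that submodule.

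The rank of $\Wh(M)$ over $\wh Z$ is additive and depends only on $M\otimes\KK$. It is positive for $\wh I(\chi)$, and so for its irreducible constituent over $\KK$. By Lemma \ref{L:sub}, $L\otimes\KK$ is a sum of such constituents. So $\Wh(L)=0$ forces $L\otimes\KK=0$, and $L$ is finitely generated.
\end{proof}

\begin{Lem}\label{L:ext}
Let $L,Q\in\MM$, with $\Wh(L)=0$ and $Q$ projective. Then $\Hom(L,Q)=\Ext^1(L,Q)=0$.
\end{Lem}
\begin{proof}
We may take $Q=\wh Q_\sigma$. The associated graded module of $Q/\m Q$ is $\C[\mathcal N]\otimes\sigma$, where $\mathcal N\subset\mathfrak s$ is cut out by the coefficients of the characteristic polynomial. The scheme $\mathcal N$ is a complete intersection of dimension $\dim_\R N$, so it has no embedded or smaller components. Hence every nonzero submodule of $Q/\m Q$ has a composition factor of Gelfand--Kirillov dimension $\dim_\R N$. Such a factor is generic (\cite{Kostant2}, \cite[Theorem 6.2]{Vogan}).

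Let $E$ be a finitely generated $\wh Z$-module. The $\m$-adic filtration of $Q\otimes_{\wh Z}E$ is separated. Since $Q$ is flat, its graded pieces are sums of copies of $Q/\m Q$. So $\Wh$ is nonzero on every nonzero submodule of $Q\otimes E$, and therefore $\Hom(L,Q\otimes E)=0$.

Taking $E=\wh Z$ gives the first assertion. If $z$ is as in Lemma \ref{L:torsion}, then $\Ext^1(L,Q)$ is a quotient of $\Hom(L,Q/zQ)$, which is zero.
\end{proof}

\begin{Thm}\label{T:proj}
Let $M,Q\in\MM$ with $Q$ projective. Then
\[
\Hom(M,Q)\longrightarrow\Hom_R(\Wh(M),\Wh(Q))
\]
is bijective.
\end{Thm}
\begin{proof}
Endomorphism rings in $\MM$ are finite over $\wh Z$, so irreducible objects have projective covers. Let $Q^\bb$ be the cover of $\pi_\bb$, and pick $w\in\Wh(Q^\bb)_\bb$ with nonzero image in $\Wh(\pi_\bb)$. Evaluation at $w$ is a map of exact functors
\begin{equation}\label{E:rep}
\Hom(Q^\bb,M)\longrightarrow\Wh(M)_\bb.
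\end{equation}
It is bijective for irreducible $M$, since both sides vanish unless $M=\pi_\bb$. So it is bijective for $M$ of finite length, and for all $M$ by passing to the limit.

We claim that $\Wh(Q^\bb)$ is free over $R_\bb$ with basis $w$. By Theorem A (1), the image of $R_\bb w$ in $\Wh(Q^\bb/\m^kQ^\bb)$ comes from a subrepresentation. This subrepresentation maps onto $\pi_\bb$, so it is everything. Hence $w$ generates. If $rw=0$, then by \eqref{E:rep} the element $r$ kills $\Wh(\wh I(\chi))$ for all $\chi\in\bb$, and $r=0$ by Lemma \ref{L:inj}.

So the theorem holds for $M=Q^\bb$, and hence for the cokernel $M_0$ of any map between finite sums of modules $Q^\bb$. For general $M$, we use \eqref{E:rep} to lift a presentation of $\Wh(M)$. This gives such an $M_0$ and a map $M_0\to M$ which becomes an isomorphism under $\Wh$. Its kernel and cokernel are killed by $\Wh$, so $\Hom(M,Q)=\Hom(M_0,Q)$ by Lemma \ref{L:ext}.
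\end{proof}

\subsection{Tensoring with the standard representation}
Let $S=\C^n$ be the standard representation of $G$, with basis $e_1,\dots,e_n$.

\begin{Prop}\label{P:tensor}
For $V\in\CC$ there are natural isomorphisms of sheaves
\[
\Wh(V\otimes S)\cong p_*q^*\Wh(V)\qquad\text{and}\qquad\Wh(V\otimes{\det}^{-1})\cong\tau_*\Wh(V).
\]
\end{Prop}
\begin{proof}
All the functors involved are exact. So by Lemma \ref{L:sub}, a natural linear map between them is an isomorphism of sheaves once it is one for each $I_k(\chi)$. For $\det^{-1}$ the identity map has this property.

The space underlying $p_*q^*\Wh(V)$ is $\Wh(V)[x]/(c(x))$, where $c(x)=\prod_i(x-a_i)\in Z[x]$. Let $E_{ij}$ be the matrix units of $\mathfrak{gl}_n(\C)$. The operator
\[
X=\sum_{i,j}E_{ij}\otimes E_{ji}+\frac{n-1}2
\]
on $V\otimes S$ commutes with $G$. Since $N$ fixes $e_1$, we can define
\[
\theta:\Wh(V)[x]/(c(x))\to\Wh(V\otimes S),\qquad\ell(v)x^j\mapsto X^j\ell(v\otimes e_1)\quad(0\leq j<n).
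\]

First we show that $\theta$ is onto. Let $F_j$ be the span of the $\ell(v\otimes e_i)$ with $i\leq j$. We have $X(v\otimes e_j)=\sum_iE_{ji}v\otimes e_i+\frac{n-1}2v\otimes e_j$, and for $i>j$,
\[
\ell(E_{ji}v\otimes e_i)=d\psi(E_{ji})\,\ell(v\otimes e_i)-\ell(v\otimes e_j).
\]
Here $d\psi(E_{ji})\neq0$ exactly when $i=j+1$. So $F_{j+1}=F_j+XF_j$, and $F_n=\sum_{j<n}X^jF_1$ as required.

Now let $V=I_k(\chi)$. Then $V\otimes S$ has an $A_k$-stable filtration with quotients $I_k(\chi^{(i)})$, where $\chi^{(i)}$ is $\chi$ with $\chi_i$ replaced by $\nu\chi_i$. So $\theta$ is bijective, by comparing dimensions. Computing with the Casimir element, we see that $X$ preserves the filtration and acts on the $i$-th quotient by $a_i+t_i$. Hence $c(X)=0$ and $\theta x=X\theta$.

It remains to compare the actions of the gamma factors, and for this we let $k\to\infty$. Both sides become free $\C[[t]]$-modules of rank $n$. Over the fraction field they split into eigenlines of $x$, because the $a_i+t_i$ are distinct. On both sides the gamma factors commute with $x$, and they act on the $i$-th line by \eqref{E:gammaI} for $\chi^{(i)}$. On the source this is the definition of $p$, and on the target it follows from the filtration. So $\theta$ is a map of sheaves.
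\end{proof}

\begin{Prop}\label{P:BS}
Let $\sigma$ be the restriction of $S^{\otimes j}\otimes\det^{-k}$ to $K$. Then $\Wh(\wh Q_\sigma)_\bb$ is the completed stalk of $\BB_{j,k}$ at $\bb$.
\end{Prop}
\begin{proof}
First let $\sigma$ be trivial. An exact $\wh Z$-linear functor preserves regular sequences, so $\Wh(\wh Q_1)$ is free over $\wh Z$. By the proof of Lemma \ref{L:sub}, $\wh Q_1$ embeds in a sum of $\wh I(\chi)$ with $\chi$ trivial on $T\cap K$. These characters have coordinates $(a_i,a_i)$, so the functions on $\XX$ act on $\Wh(\wh Q_1)$ through $\Delta$.

The module $\wh Q_1\otimes\KK$ is semisimple, and its endomorphism ring is $(\wh Q_1)^K\otimes\KK=\KK$. So it is irreducible. Counting $K$-fixed vectors, we see that $\wh I(\chi)\otimes\KK$ is a sum of $[\KK':\KK]$ copies of it. This number is also the rank of $\Wh(\wh I(\chi))=\C[[t]]$. Hence $\Wh(\wh Q_1)$ has rank one, which proves the case $j=k=0$.

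For any $\sigma$, and any $V\in\CC$ killed by a power of $\m_\la$, we have
\[
\Hom_K(\sigma\otimes S,V)=\Hom_K(\sigma,V\otimes S^*)=\varinjlim_l\bigoplus_{\la'}\Hom\big((Q_\sigma/\m_{\la'}^lQ_\sigma)\otimes S,\,V\big),
\]
where $\la'$ runs over the points obtained by lowering one entry of $\la$ by $1$. By Yoneda's lemma, the $\la$-part of the inverse system appearing on the right is isomorphic, as a pro-object, to $(Q_{\sigma\otimes S}/\m_\la^lQ_{\sigma\otimes S})_l$. The analogous statement holds for $\det^{-1}$. We apply $\Wh$, use Proposition \ref{P:tensor}, and take the limit over $l$. The result follows by induction on $j$ and $k$.
\end{proof}

\subsection{Proof of Theorem C}
Let $\pi$ be an irreducible representation, with projective cover $Q\in\MM$. By Theorem \ref{T:proj}, $\Wh(Q)$ is indecomposable, so it is supported at a single point $\bb$.

If $\pi$ occurs in $I(\chi)$, there is a nonzero map $Q\to\wh I(\chi)$. Its image is torsion free over $\wh Z$, so the map stays nonzero under $\Wh$ by Lemma \ref{L:torsion}. Hence $\chi\in\bb$. Thus $\pi$ lies in $\CC_\bb$ for this $\bb$ and for no other. By Theorem \ref{T:proj}, there are no nonzero maps between projective covers belonging to different points over $\la$. Points over different $\la$ are separated by $Z$. This gives $\CC=\bigoplus_\bb\CC_\bb$.

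The category $\CC_\bb$ has finitely many irreducible objects, and every $K$-type occurs in some $S^{\otimes j}\otimes\det^{-k}$. So for large $r$ and
\[
\sigma=\bigoplus_{0\leq j,k\leq r}S^{\otimes j}\otimes{\det}^{-k},
\]
the module $\wh Q_\sigma$ maps onto each of these objects. Let $Q_\bb$ be the sum of the indecomposable summands of $\wh Q_\sigma$ that belong to $\bb$. By Morita theory, $\Hom(Q_\bb,-)$ is an equivalence from $\CC_\bb$ onto the category of finite dimensional right $\End(Q_\bb)$-modules. Finally,
\[
\End(Q_\bb)=\End_{R_\bb}(\Wh(Q_\bb))=\End_{R_\bb}(B_\bb)
\]
by Theorem \ref{T:proj} and Proposition \ref{P:BS}. \qed

\end{document}
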